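\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\A}{\mathbf A}
\newcommand{\T}{\mathbf T}
\newcommand{\mO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\HH}{\mathrm H}
\newcommand{\mf}{\mathfrak}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
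\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}

\title{Eisenstein congruences over CM fields and logarithmic rank bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the Galois cohomology of a mod $p$ representation arising from $\GL_n$ over a CM field by a constant times the logarithm of its level, under mild conditions on its image. No self-duality is assumed, and the constant is independent of the field of coefficients. It follows that every abelian variety $A/\Q$ of $\GL_2$-type satisfies $\rank A(\Q)\le C\log N_A$ with $C$ absolute, as the Birch--Swinnerton-Dyer conjecture predicts. The proof places the representation in the boundary of a unitary Shimura variety and shows that cohomology classes force exponentially many congruent cusp forms. The main tool is a Taylor--Wiles argument for representations with values in an order.
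\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns the size of the Galois cohomology of a mod $p$ representation with large image. On a curve over a finite field of characteristic other than $p$, the Grothendieck--Ogg--Shafarevich formula bounds this cohomology linearly in the degree of the conductor, whatever the monodromy group is. We prove an inequality of the same shape for representations arising from $\GL_n$ over a CM field. From it we deduce, for all abelian varieties of $\GL_2$-type, the rank bound predicted by Mestre's work \cite{Mes}.

A few definitions are needed first. Let $F$ be a totally real or CM field. Let $\Sigma$ be a finite set of primes containing $p$ and the primes ramified in $F$, and let $\Gal_{F,\Sigma}$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma$ and $\infty$. For a continuous representation $V:\Gal_{F,\Sigma}\to\GL_n(\ol\F_p)$ with prime-to-$p$ Artin conductor $\mf f(V)$, put
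\[
\mathsf N(V,\Sigma)=N_{F/\Q}\mf f(V)\cdot\prod_{\ell\in\Sigma}\ell .
\]
We call $V$ \emph{automorphic of level $\Sigma$} if its system of Hecke eigenvalues occurs in $\HH^*(X_K,\ol\F_p)$, where $X_K$ is a locally symmetric space for $\GL_n/F$ whose level $K$ is neat and is maximal outside $\Sigma$. Torsion classes are allowed; their Galois representations were constructed by Scholze \cite{Sch}. A representation is \emph{decomposed generic} if there is a prime $\ell\ne p$, split completely in $F$, above which it is unramified with Frobenius eigenvalues satisfying $\alpha_i/\alpha_j\neq\ell$ for $i\ne j$. We consider the following conditions.
\begin{enumerate}[label=(\alph*)]
\item $p>2n+2$ and $\zeta_p\notin F$.
\item $V|_{\Gal_{F(\zeta_p)}}$ is irreducible, and has order greater than $2$ if $n=1$.
\item $V\oplus 1$ is decomposed generic.
\end{enumerate}

\begin{theorem}\label{thm:main}
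Suppose that $F$ is a CM field containing an imaginary quadratic field in which $p$ splits. If $V$ is automorphic of level $\Sigma$ and \textup{(a)--(c)} hold, then
\[
\dim\HH^1(\Gal_{F,\Sigma},V)+\dim\HH^1(\Gal_{F,\Sigma},\ad V)\le C\log\mathsf N(V,\Sigma),
\]
where $C$ depends only on $n$ and $[F:\Q]$.
\end{theorem}

The point is that $C$ does not depend on the field generated by the traces of $V$. In characteristic zero the theorem bounds Bloch--Kato Selmer groups.

\begin{corollary}\label{cor:selmer}
Let $F$ be any totally real or CM field, with discriminant $D_F$. Let $\pi$ be a regular algebraic cuspidal representation of $\GL_n(\A_F)$ of conductor $\mf n$, and let $r_\pi$ be its $p$-adic Galois representation. If the reduction of $r_\pi$ satisfies \textup{(a)--(c)}, then
\[
\dim\HH^1_f(F,r_\pi)\le C(n,[F:\Q])\,\log\bigl(p\,|D_F|\,N_{F/\Q}\mf n\bigr).
\]
\end{corollary}

For instance, if $F=\Q$, $n\geq 2$, $p>2n+2$ and the residual image contains $\SL_n(\F_p)$, this applies to all Tate and Dirichlet twists of $\pi$. For $\GL_2/\Q$ no condition on the image is required.

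\begin{theorem}\label{thm:gl2}
Let $p\ge7$ and let $V:\Gal_{\Q,\Sigma}\to\GL_2(\ol\F_p)$ be odd. Then $\dim\HH^1(\Gal_{\Q,\Sigma},V)\le C_p\log\mathsf N(V,\Sigma)$. The constant depends only on $p$, and can be taken absolute if $V|_{\Gal_{\Q(\zeta_p)}}$ is irreducible.
\end{theorem}

\begin{theorem}\label{thm:rank}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}
\item Every abelian variety $A/\Q$ of $\GL_2$-type, of any dimension and with any nebentypus, satisfies $\rank A(\Q)\le C\log N_A$, where $N_A$ is the conductor of $A$.
\item For every elliptic curve $E/\Q$ and every Dirichlet character $\chi$ of conductor $f_\chi$, of any order, the multiplicity of $\chi$ in $E(\ol\Q)\otimes\C$ is at most $C\log(N_Ef_\chi)$.
\end{enumerate}
\end{theorem}

In particular $\rank J_1(N)(\Q)\le C\dim J_1(N)\cdot\log N$.

\subsection{History}

Mestre \cite{Mes} used Weil's explicit formula to bound the order of vanishing of an $L$-function by a constant times the logarithm of its conductor. Together with the conjectures of Birch--Swinnerton-Dyer and Bloch--Kato \cite{BK}, this predicts bounds such as Theorem \ref{thm:rank}. Analytic ranks of modular Jacobians were then studied by Brumer \cite{Bru} and by Kowalski--Michel \cite{KM}, among others.

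Much less is available for algebraic ranks. The theorems of Kolyvagin--Logachev \cite{KL} and Kato \cite{Kat} determine the rank in cases where the analytic rank is at most one, and Mazur's descent \cite{Maz} requires an Eisenstein prime. The general bound of Ooe--Top \cite{OT}, corrected by R\'emond \cite{Rem}, has the form $\rank A(\Q)\le c(\dim A)\log N_A$. It goes through the class group of a division field, so $c$ grows at least exponentially. This loss remains for a newform factor of $J_1(N)$, because the small primes may be inert in its Hecke field. We know of no earlier bound in the literature that is polynomial in $\dim A$ and $\log N_A$ for all $A$ of $\GL_2$-type.

\subsection{Proof method}

Here is the model for the argument. When the method of Taylor--Wiles \cite{TW} applies to an irreducible $\ol\rho$, the mod $p$ Hecke algebra is a complete intersection whose tangent space is a Selmer group of $\ad\ol\rho$. A complete intersection of embedding dimension $h$ has length at least $2^h$. The number of cusp forms is polynomial in the level, so $h$ is logarithmic.

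A general $V$ is not a constituent of the adjoint of an irreducible representation of bounded dimension. We therefore work with
\begin{equation}\label{eq:rhobar}
\ol\rho=W\oplus W^{c,\vee}(-1-2n),\qquad W=(V\oplus1)\otimes\psi,
\end{equation}
for an auxiliary character $\psi$. Now $V$ is a summand of $\ad\ol\rho$, but $\ol\rho$ is reducible and none of its constituents is conjugate self-dual. There are four steps.
\begin{enumerate}
\item Find $\ol\rho$ in the boundary cohomology of $U(n+1,n+1)$, and lift it to the irreducible representation $\rho$ of a cusp form of controlled level.
\item Construct Taylor--Wiles primes for coefficients in certain non-semisimple algebras.
\item Starting from cohomology classes of $\ad\ol\rho$, deform $\rho$ inside the order spanned by its image to a point with many tangent vectors.
\item Show that this point and its tangent vectors lie on the patched Hecke algebra, and estimate a multiplicity there.
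\end{enumerate}
Step 1 is Proposition \ref{prop:lift}. The other steps combine to give the following statement, whose precise form is Theorem \ref{thm:count}.

\begin{theorem}
Suppose that a space of forms on a definite unitary group, supercuspidal at $p$ and of level $\Sigma$, has rank $D>0$ after localisation at $\ol\rho$. Under the hypotheses of \S\ref{ssec:setup}, each block $\Hom(V_j,V_i)$ of $\ad\ol\rho$ has $\HH^1$ of dimension $O(\log D+\#\Sigma)$.
\end{theorem}

\subsection{Related work on Eisenstein congruences}

Since Ribet \cite{Rib76}, Eisenstein congruences have mostly been used to construct Galois cohomology classes. The generalised matrix algebras of Bella\"iche--Chenevier \cite{BC09} were developed for this purpose. Wake--Wang-Erickson \cite{WWE} relate the rank of Mazur's Eisenstein Hecke algebra to Galois cohomology. Residually reducible lifting theorems are due to Skinner--Wiles \cite{SW}, Pan \cite{Pan} and Dotto--Thorne \cite{DT} in dimension two. The theorem of Allen--Newton--Thorne \cite{ANT} holds in any dimension, but it needs conjugate self-dual constituents and a Steinberg place, so it does not cover \eqref{eq:rhobar}.

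\subsection{What is used and what is new}

Step 1 depends on the vanishing theorem of Caraiani--Scholze and Koshikawa \cite{CS,Kos}, which is why (c) appears. It uses the observation of McDonald \cite[\S5]{McD} that this vanishing makes middle degree homology torsion-free even at Eisenstein ideals; see also Ivan\v ci\'c--McDonald \cite{IM}. Obtaining supercuspidal forms from a character which is trivial mod $p$ is a known device, developed in \cite{FS}. Our Taylor--Wiles level structures are Thorne's \cite{Tho}. Patching pseudocharacters and then completing at a point of characteristic zero follows Pan \cite{Pan} and Newton--Thorne \cite{NT}.

The new parts are Steps 2 and 3 and the count in Step 4. No $R=\T$ theorem for $\ol\rho$ is proved or needed.

\subsection{Contents}

Sections \ref{sec:cusp}, \ref{sec:tw}, \ref{sec:order} and \ref{sec:count} carry out the four steps in order. Section \ref{sec:final} estimates the number of cusp forms and proves the results above.

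\subsection{Notation and conventions}

We fix $\ol\Q_p\simeq\C$ and normalise Hecke polynomials and Galois representations as in \cite{ACC}. The cyclotomic character is $\eps$, and $(j)$ denotes a twist by $\eps^j$. For an imaginary CM field $F$ we write $F^+$ for its maximal totally real subfield and $c\in\Gal_{F^+}$ for a complex conjugation. The field $L/\Q_p$ is finite and sufficiently large, with integers $\mO$, uniformiser $\varpi$ and residue field $k$. Representations and cocycles are continuous, and $h^i=\dim\HH^i$.

\section{Cusp forms congruent to boundary classes}\label{sec:cusp}

In this section we lift \eqref{eq:rhobar} to a cusp form.

\subsection{Simple supercuspidal forms}

Let $m\geq2$, let $v\mid p$ be a place of an imaginary CM field $F$, and let $I_v\subset\GL_m(F_v)$ be the pro-$p$ Iwahori subgroup. An \emph{affine generic} character of $I_v$ is one of the form
\[
g\mapsto\psi_1(g_{12})\cdots\psi_{m-1}(g_{m-1,m})\,\psi_m(\varpi_v^{-1}g_{m1}),
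\]
where the $\psi_i$ are non-trivial additive characters of the residue field. It is trivial mod $\varpi$. An irreducible representation containing such a character is supercuspidal, and there are only finitely many of these up to unramified twist \cite[\S9]{GR}. They are called \emph{simple supercuspidal}.

\begin{definition}
A \emph{$\Sigma$-form} on $\GL_m/F$ is a conjugate self-dual cuspidal representation $\Pi$ of $\GL_m(\A_F)$ which is regular algebraic of weight zero, unramified outside $\Sigma$, and simple supercuspidal at every place above $p$.
\end{definition}

The representation $r_\Pi$ of a $\Sigma$-form is de Rham with Hodge--Tate weights $0,\dots,m-1$. It matches $\Pi$ under the local Langlands correspondence at every finite place \cite{Car12,Car14}. Its Weil--Deligne representations above $p$ are irreducible, so $r_\Pi$ is irreducible. By \cite{BC11}, for every choice of $c$ there is a perfect \emph{symmetric} pairing with
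\begin{equation}\label{eq:pairing}
\langle r_\Pi(g)x,\,r_\Pi(cgc)y\rangle=\eps(g)^{1-m}\langle x,y\rangle .
\end{equation}

\subsection{The middle degree}

For the rest of this section $F$ and $\Sigma$ are as in Theorem \ref{thm:main}, and $2,3\in\Sigma$. Let $\wt G_n=U(n,n)$ be the quasi-split unitary group over $F^+$. Its locally symmetric spaces $\wt X_K$ have real dimension $2d$, where $d=n^2[F^+:\Q]$, and $\partial\wt X_K$ denotes the Borel--Serre boundary. All levels are neat and hyperspecial outside $\Sigma$. We use the Hecke operators at the places outside $\Sigma$ which split in $F$. A semisimple representation $\ol\sigma:\Gal_{F,\Sigma}\to\GL_{2n}(k)$ with $\ol\sigma^{c}\simeq\ol\sigma^\vee(1-2n)$ determines a maximal ideal $\wt{\mf m}$ of this Hecke algebra. We say that $\ol\sigma$ \emph{occurs} in a Hecke module if $\wt{\mf m}$ is in its support.

We write $\wt\HH^i$ and $\wt\HH^i_c$ for the direct limits over the level at $p$ of the cohomology with coefficients in $k$. Two theorems will be used.
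\begin{enumerate}[label=(V\arabic*)]
\item If $\ol\sigma$ is decomposed generic, then $\HH^i(\wt X_K,k)_{\wt{\mf m}}=0$ for $i<d$ and $\HH^i_c(\wt X_K,k)_{\wt{\mf m}}=0$ for $i>d$ (\cite[Theorem 1.1]{CS}, \cite[Theorem 1.3]{Kos}).
\item We have $\wt\HH^i=0$ for $i>d$, and $\wt\HH^d_c\to\wt\HH^d$ is surjective (\cite[Theorem 1.4]{HJ}; the centre of $\wt G_n$ is compact at infinity, so the Leopoldt hypothesis there holds).
\end{enumerate}

\begin{lemma}\label{lem:cusp}
Suppose that $\ol\sigma$ is decomposed generic and occurs in some $\HH^*(\partial\wt X_K,k)$. Then there is a cuspidal representation $\wt\pi$ of $\wt G_n(\A_{F^+})$ which contributes to some $\HH^*_c(\wt X_{K'},\ol\Q_p)$ and whose base change is a $\Sigma$-form $\Pi$ with $\ol r_\Pi^{\,\rm ss}\simeq\ol\sigma$.
\end{lemma}

\begin{proof}
The representation $\ol\sigma$ occurs in $\HH^*(\wt X_K,k)$ or in $\HH_c^*(\wt X_K,k)$. Poincar\'e duality exchanges the two cases and replaces each system of eigenvalues by its contragredient. The hypothesis and conclusion are stable under this operation, so we assume the first case.

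Let $I=\prod_{v\mid p}I_v\subset\wt G_n(F^+\otimes\Q_p)$, and let $\theta$ be a product of affine generic characters. Shrink $K^p$ at $2$ and $3$ so that $K^pI$ is neat. The localised completed homology and Borel--Moore homology are computed by minimal complexes $C$ and $C^{\rm BM}$ of finite free $\mO[[I]]$-modules \cite[\S2.1]{GN}. Their ranks in each degree are the localised mod $\varpi$ Betti numbers at level $K^pI$. By the Hochschild--Serre spectral sequence $\wt\HH^*_{\wt{\mf m}}\ne0$.

By (V1) and (V2), the homology of $C\otimes k$ lies in degree $d$ and embeds in $\HH_d(C^{\rm BM}\otimes k)$. By (V1), $C^{\rm BM}$ is zero above degree $d$. Thus $\HH_d(C\otimes k)$ is a non-zero submodule of a free $k[[I]]$-module. It therefore has positive rank over the noetherian domain $k[[I']]$, for $I'\subset I$ open and uniform. Hence $C$ has non-zero Euler characteristic, and so does $C\otimes_{\mO[[I]],\theta}L$.

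It follows that the $\theta$-part of $\varinjlim_{K_p}\HH^*(\wt X_{K^pK_p},\mO)_{\wt{\mf m}}[1/p]$ is non-zero, possibly after replacing $\theta$ by $\theta^{-1}$. Boundary cohomology in characteristic zero is built from proper parabolic inductions, so it has no $\theta$-part. This part is therefore the same for $\HH^*_c$ and $\HH^*$, and comes from the discrete spectrum. A discrete representation $\wt\pi$ contributing to it is supercuspidal at $p$, hence cuspidal.

By \cite[Theorem A.1]{Shin}, applied as in \cite[Theorem 2.3.3]{ACC} and its proof, $\wt\pi$ has a conjugate self-dual isobaric base change $\Pi$ of weight zero which is compatible with $\wt\pi$ outside $\Sigma$ and above $p$. It is supercuspidal at $p$, hence cuspidal.
\end{proof}

\subsection{Two boundary strata}

\begin{proposition}\label{prop:lift}
Let $V_1$ be irreducible of dimension $n$ and automorphic of level $\Sigma$, and let $V_2$ be a character of $\Gal_{F,\Sigma}$. Put $W=V_1\oplus V_2$, and suppose that $\ol\rho=W\oplus W^{c,\vee}(-1-2n)$ is decomposed generic. Then $\ol\rho\simeq\ol r_\Pi^{\,\rm ss}$ for a $\Sigma$-form $\Pi$ on $\GL_{2n+2}/F$.
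\end{proposition}

\begin{proof}
Multiplying by a function of the determinant shows that automorphy of level $\Sigma$ is preserved by twisting. So $V_1(1)$ is automorphic of level $\Sigma$. By \cite[Theorem 2.4.4]{ACC} the representation
\[
\ol\sigma=V_1(1)\oplus V_1(1)^{c,\vee}(1-2n)
\]
occurs in the boundary cohomology of $\wt G_n$. It is a twist of a summand of $\ol\rho$, hence decomposed generic. Lemma \ref{lem:cusp} gives a cusp form $\wt\pi$ whose Galois representation $\sigma$ is irreducible and reduces to $\ol\sigma$.

Let $\chi$ be the Teichm\"uller lift of $V_2$. Let $P\subset\wt G_{n+1}$ be the parabolic with Levi factor $\Res_{F/F^+}\GL_1\times\wt G_n$. In the limit over all levels, the compactly supported $\ol\Q_p$-cohomology of the stratum of $P$ contains the unnormalised induction of that of its Levi factor as a direct summand. It therefore involves the induction of $\chi\otimes\wt\pi^\infty$. At a split place the Levi factor is $\GL_1\times\GL_{2n}\times\GL_1$, and the Hecke eigenvalues of this induction are those of
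\begin{equation}\label{eq:klingen}
\chi\oplus\sigma(-1)\oplus\chi^{c,\vee}(-1-2n).
\end{equation}
This representation reduces to $\ol\rho$.

We claim that no other stratum has a class with these eigenvalues and in the same Bernstein component at a place $v\mid p$. The cuspidal support of that component contains a supercuspidal representation of $\GL_{2n}(F_v)$. So a stratum with Levi factor $\prod_j\Res_{F/F^+}\GL_{a_j}\times\wt G_b$ can contribute only if $2b\ge2n$ or some $a_j\ge 2n$. As $\sum a_j+b=n+1$, this leaves $P$ and, when $n=1$, the Siegel parabolic. A class on the latter would come from a cohomological representation of $\GL_2(\A_F)$ with a supercuspidal component, which is cuspidal. By \cite{HLTT}, \eqref{eq:klingen} would then be $r\oplus r^{c,\vee}(-3)$ with $\dim r=2$. This is impossible, since \eqref{eq:klingen} has exactly one constituent of dimension two. The claim follows.

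The spectral sequence of the stratification now shows that the eigenvalues of \eqref{eq:klingen} occur in the $\ol\Q_p$-cohomology of the whole boundary. Hence $\ol\rho$ occurs in its cohomology with coefficients in $k$. Apply Lemma \ref{lem:cusp} to $\wt G_{n+1}$.
\end{proof}

\section{Taylor--Wiles primes for algebras}\label{sec:tw}

Taylor--Wiles primes are normally chosen to kill a dual Selmer group with coefficients in a matrix algebra. Here we do this for algebras with an arbitrarily large radical.

\subsection{Setting}\label{ssec:setup}

The following assumptions hold in Sections \ref{sec:tw}--\ref{sec:count}. The field $F$ is imaginary CM, $F/F^+$ is unramified at all finite places, and $[F^+:\Q]$ is even. The set $\Sigma$ contains $p$, but need not contain the primes ramified in $F$. Every place in the set $S$ of places of $F^+$ above $\Sigma$ splits in $F$. For a split place $v$ we choose a place of $F$ above it, and write $G_v\subset\Gal_F$ for a decomposition group. We put $m=2n+2$, and assume $p>m$ and $\zeta_p\notin F$.

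We fix a $\Sigma$-form $\Pi$ on $\GL_m/F$ and put $\rho=r_\Pi$. We assume that
\[
\ol\rho:=\ol r_\Pi^{\,\rm ss}=V_1\oplus V_2\oplus V_3\oplus V_4,\qquad \dim V_1=n,\quad\dim V_2=1,\quad V_{5-i}=V_i^{c,\vee}(1-m),
\]
and that $k$ contains all eigenvalues of all $\ol\rho(g)$. Let $H\subset\Gal_{F,\Sigma}$ be the subgroup fixing $F(\zeta_{p^\infty})$. Finally we assume:
\begin{enumerate}[label=(H\arabic*)]
\item The $V_i|_H$ are absolutely irreducible and pairwise non-isomorphic. If $n=1$, then $(V_1\otimes V_2^\vee)|_H$ has order greater than $2$.
\item Some $\gamma\in H$ acts on $V_1\oplus V_2$ by a scalar $\zeta$ and on $V_3\oplus V_4$ by $\zeta^{-1}$, where $\zeta^2$ has order at least $(n+1)^2+2$.
\end{enumerate}

For an element $g$ of a profinite group and $\alpha\in k^\times$, let $e_\alpha(g)\in\mO[[\ol{\langle g\rangle}]]$ be the idempotent of the local factor in which $g$ reduces to $\alpha$ (or zero if there is none). We use the same symbol for its image under any representation.

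\subsection{Detecting cohomology classes}

\begin{definition}
A \emph{block algebra} is a finite-dimensional $k$-algebra $A$, with radical $J$, together with a homomorphism $r:\Gal_{F,\Sigma}\to A^\times$ such that:
\begin{enumerate}
\item $A/J=\prod_i\End(V_i)$, and $r$ reduces to $\ol\rho$;
\item $e_iJe_i=0$, where $e_1,\dots,e_4$ are orthogonal idempotents lifting the identities of the four factors;
\item $r(H)$ spans $A$.
\end{enumerate}
\end{definition}

The Galois group acts on $A$ by conjugation.

\begin{proposition}\label{prop:detect}
Let $A$ be a block algebra, and let $\xi$ be a cocycle with non-zero class in $\HH^1(\Gal_{F,\Sigma},A^\vee(1))$. Then $\langle\xi(g),e_\alpha(g)\rangle\ne0$ for some $g\in H$ and $\alpha\in k^\times$.
\end{proposition}

\begin{proof}
Suppose instead that
\begin{equation}\label{eq:star}
\langle\xi(g),e\rangle=0\quad\text{for all $g\in H$ and all idempotents $e\in k[r(g)]$.}
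\end{equation}
This condition is unchanged if we add a coboundary to $\xi$. Let $\wt A=A\oplus A^\vee$ be the square-zero extension of $A$ by its dual bimodule, and define $\tau:\wt A\to k$ by $\tau(a+\lambda)=\lambda(1)$. Then $\tau(xy)=\tau(yx)$. The map $g\mapsto(1+\xi(g))r(g)$ is a homomorphism $H\to\wt A^\times$. Call its image $\Gamma$, and regard $\xi$ as a function on $\Gamma$. Adding a coboundary to $\xi$ conjugates $\Gamma$ by an element of $1+A^\vee$. In particular $\tau$ vanishes on the elements of $\Gamma$ of order prime to $p$, which we call \emph{semisimple}. We first show that $\tau$ vanishes on all of $\Gamma$.

\emph{Step 1: reduction to two blocks.} Replacing $\gamma$ by a $p$-power and adjusting $\xi$, we may assume that the image of $\gamma$ in $\Gamma$ is semisimple and that $\xi(\gamma)=0$. Then $\gamma=\zeta f+\zeta^{-1}(1-f)$ for an idempotent $f\in A$. Let $\Gamma_0\subset\Gamma$ be the centraliser of $f$, and let $U$ be the kernel of $\Gamma\to(A/J)^\times$, which is a $p$-group.

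Call $g\in\Gamma$ \emph{separated} if it has no common eigenvalue on $V_1\oplus V_2$ and $V_3\oplus V_4$. A separated $g$ is conjugate under $U$ to an element of $\Gamma_0$. Indeed, let $s$ be its semisimple part. The group $\langle s,\gamma\rangle U/U$ is abelian of order prime to $p$, so by Hall's theorem we may conjugate until $s$ commutes with $\gamma$. The spectral idempotent of $s$ for its eigenvalues on $V_1\oplus V_2$ then commutes with $f$ and is congruent to $f$ modulo the radical. So it equals $f$, and $g$ commutes with $f$.

By (H2), for any $g\in\Gamma$ the element $g\gamma^j$ is separated for two values of $j$ with distinct $\zeta^{2j}$. It follows that $\Gamma_0U=\Gamma$. Moreover
\[
\tau(g\gamma^j)=\zeta^j\tau(gf)+\zeta^{-j}\tau(g(1-f)),
\]
so $\tau$ vanishes on $\Gamma$ if it vanishes on $\Gamma_0$. The pairs $(V_1,V_2)$ and $(V_4,V_3)$ satisfy the same hypotheses. It thus suffices to show that $\tau$ vanishes on the subgroup $\Gamma_1=f\Gamma_0$ of $(f\wt Af)^\times$. Condition \eqref{eq:star} holds for $\Gamma_1$: if $g\in\Gamma_0$ and $g\gamma^j$ is separated, then $\xi(g\gamma^j)=\xi(g)$, and the spectral idempotents of $fg$ are among those of $g\gamma^j$.

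\emph{Step 2: the unipotent part of $\Gamma_1$ is abelian.} We write $1$ for the unit $f$ of $f\wt Af=A_1\oplus A_1^\vee$, where $A_1=fAf$. The radical of $A_1$ has square zero, and the quotient by it is $\ol A_1=\End(V_1)\times\End(V_2)$. Let $R$ be the radical of $f\wt Af$, and put $Z=\ol A_1^\vee\subset R$. Then $R^2\subset Z$ and $RZ=ZR=0$. Put $U_1=\Gamma_1\cap(1+R)$, so that $\ol\Gamma_1=\Gamma_1/U_1$ is the image of $H$ in $\ol A_1^\times$. Since $p\ge2n+3$, we have the following.
\begin{enumerate}[label=(\roman*)]
\item The semisimple elements of $\Gamma_1$ span $\ol A_1$. Indeed, they span $\End(V_1)$ by \cite[Theorem 9]{GHTT}. If they did not span $\ol A_1$, their span would be the graph of a conjugation-invariant linear form on $\End(V_1)$. The character $V_2$ would then be a multiple of $\tr V_1$ on $H$, contrary to (H1).
\item $\Ext^1_{\ol\Gamma_1}(V_i,V_j)=0$ for $i,j\in\{1,2\}$. Indeed, an extension together with any missing constituent is a faithful module of dimension at most $2n+1$. For a finite group with no non-trivial normal $p$-subgroup, a faithful module of dimension at most $p-2$ is semisimple \cite[Theorem A]{Gur}.
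\end{enumerate}

Let $U'\subset U_1$ be an abelian normal subgroup of $\Gamma_1$. We claim that
\begin{equation}\label{eq:log}
\tau(s\log u)=0\quad\text{for all $u\in U'$ and all semisimple $s\in\Gamma_1$.}
\end{equation}
The left side is additive in $u$ and is unchanged when $u$ is conjugated by $s$. By averaging we may assume that $u$ commutes with $s$. We may also arrange that $\xi(s)=0$. Write $u=(1+\lambda)(1+a)$ with $\lambda\in A_1^\vee$ and $a\in A_1$. Both $\lambda$ and $a$ commute with $s$, and $\log u=\lambda+a+\frac12[\lambda,a]$. Hence $\tau(s\log u)=\langle\lambda,s\rangle=\langle\xi(us),s\rangle$. This is zero by \eqref{eq:star}, because $s$ is a linear combination of the spectral idempotents of $(1+a)s$.

Taking $U'=U_1\cap(1+Z)$ in \eqref{eq:log} and using (i), we find that this group is trivial. It contains the commutator subgroup of $U_1$, so $U_1$ is abelian. Let $\mf u$ be the $k$-span of $\log U_1$. Its elements commute with one another, and \eqref{eq:log} gives $\tau(s\mf u)=0$ for every semisimple $s$.

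\emph{Step 3: $\mf u^2=0$.} Put $W'=\Hom(V_2,V_1)$, an absolutely irreducible $\ol\Gamma_1$-module. As $\ol A_1$-bimodules,
\[
R/Z=(W'\otimes M)\oplus(W'^\vee\otimes M'),\qquad Z=(W'\otimes W'^\vee)\oplus k
\]
for some multiplicity spaces $M$ and $M'$. Let $\beta(X,Y)$ be the first component of $XY\in Z$. It depends only on the component of $X$ in $W'\otimes M$ and that of $Y$ in $W'^\vee\otimes M'$. Multiplication is a bimodule map, so $\beta$ is induced by a pairing $M\times M'\to k$. Also $\beta$ is symmetric on the image $\ol{\mf u}$ of $\mf u$ in $R/Z$.

If $W'\not\simeq W'^\vee$, then $\ol{\mf u}$ is the sum of its two components, and symmetry gives $\beta=0$ on $\ol{\mf u}$. If $W'\simeq W'^\vee$, then $n\ge2$ by (H1). In this case $\ol{\mf u}=W'\otimes M''$, and on it $\beta(w\otimes a,w'\otimes a')=b(a,a')\,w\otimes w'$ for a bilinear form $b$. Taking $w$ and $w'$ independent, symmetry forces $b=0$. The second component of $XY$ is detected by $\tau$, and by the trace property its value is $\tau(\beta(Y,X))=0$. So $\mf u^2=0$.

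Let $C_1$ be the span of $\Gamma_1$. The ideal $C_1\mf u$ has square zero, and $C_1/C_1\mf u$ is a quotient of $k[\ol\Gamma_1]$ with simple modules $V_1$ and $V_2$. By (ii) it equals $\ol A_1$. By (i), $C_1$ is spanned by $C_1\mf u$ and the semisimple elements. Step 2 now gives $\tau(C_1\mf u)=0$, and then $\tau(C_1)=0$. Thus $\tau$ vanishes on $\Gamma$.

\emph{Step 4: conclusion.} The span of $\Gamma$ surjects onto $A$. Its intersection with $A^\vee$ is a sub-bimodule killed by $\tau$, hence zero. So the span is the graph of a derivation $\delta:A\to A^\vee$, and $\xi(g)=\delta(r(g))r(g)^{-1}$ for $g\in H$. The right side defines a cocycle of all of $\Gal_{F,\Sigma}$ with values in the \emph{untwisted} module $A^\vee$. The class of $\xi|_H$ is therefore invariant under both the twisted and the untwisted action of $\Gal_{F,\Sigma}$. Since $\zeta_p\notin F$, it is zero.

So $\xi$ is inflated from $\HH^1(\Gal_{F,\Sigma}/H,(A^\vee)^H(1))$. Because $r(H)$ spans $A$, the abelian group $\Gal_{F,\Sigma}/H$ acts on these coefficients through the non-trivial character $\eps\bmod p$. This cohomology group vanishes, which is a contradiction.
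\end{proof}

\subsection{Choosing the primes}

Let $\cA$ be an $\mO$-algebra with an anti-involution $*$. A homomorphism $r:\Gal_F\to\cA^\times$ is \emph{polarised} if $r(cgc)^*\,r(g)=\eps(g)^{1-m}$. In that case $\Gal_{F^+}$ acts on $\cA$, with $\Gal_F$ acting by conjugation and $c$ by $x\mapsto-x^*$. Such an $r$ is the same as a homomorphism from $\Gal_{F^+}$ to $(\cA^\times\times\mO^\times)\rtimes\langle c\rangle$ with fixed multiplier and with $c\mapsto c$. Since $p$ is odd, lifting $r$ across a $*$-stable square-zero ideal $M$ is governed by the cohomology of $\Gal_{F^+}$ with coefficients in $M$.

A \emph{Taylor--Wiles set of level $N$} is a finite set $Q$ of places $v\notin S$ of $F^+$, split in $F$ and of norm $1$ mod $p^N$, with some additional data. For each $v\in Q$ we choose a Frobenius lift $\varphi_v\in G_v$, an element $\sigma_v\in G_v$ generating tame inertia, and an eigenvalue $\alpha_v$ of $\ol\rho(\varphi_v)$. We put $e_v=e_{\alpha_v}(\varphi_v)$. A representation $r$ is \emph{of Taylor--Wiles type at $v$} if
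\begin{equation}\label{eq:TW}
r(\sigma_v)=1+(\delta_v-1)\,r(e_v)
\end{equation}
for a scalar $\delta_v$ in the coefficient ring.

Let $A$ be a polarised block algebra, and let $M$ be a quotient of $A$ by a $*$-stable ideal. Define $\HH^1_Q(M)\subset\HH^1(\Gal_{F^+,S\cup Q},M)$ by the following conditions: the class is trivial at each $v\in S$, and its value on $\sigma_v$ lies in $ke_v$ for each $v\in Q$. By local duality, the dual Selmer group is
\[
\HH^1_{Q^\perp}(M^\vee(1))=\{\xi\in\HH^1(\Gal_{F^+,S},M^\vee(1)):\ \langle\xi(\varphi_v),e_v\rangle=0\text{ for all }v\in Q\}.
\]

\begin{corollary}\label{cor:primes}
There are an integer $q$ and, for every $N\geq1$, a Taylor--Wiles set $Q_N$ of level $N$ and size $q$ such that $\HH^1_{Q_N^\perp}(M^\vee(1))=0$ for every such quotient $M$ of $A$. Moreover $\HH^0(\Gal_F,M^\vee(1))=0$.
\end{corollary}

\begin{proof}
Take $q=h^1(\Gal_{F^+,S},A^\vee(1))$. Restriction to $\Gal_{F,\Sigma}$ is injective on this group. By Proposition \ref{prop:detect} and Chebotarev's theorem, any given non-zero class can be excluded by one place. This settles the case $M=A$.

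Any finite $A$-bimodule is filtered by modules $\Hom(V_j,V_i)$. By (H1) and the assumption $\zeta_p\notin F$, its Tate twist has no $\Gal_F$-invariants. Applied to $M^\vee$, this gives the last assertion. Applied to the dual of $\ker(A\to M)$, it shows that $\HH^1(M^\vee(1))$ injects into $\HH^1(A^\vee(1))$.
\end{proof}

\section{Deformations with values in an order}\label{sec:order}

We now turn cohomology classes of $\ad\ol\rho$ into a deformation of $\rho$ which is constant at the places in $S$.

\subsection{The order spanned by the image}

Let $*$ be the adjoint involution of $M_m(L)$ for the pairing \eqref{eq:pairing}. Let $E\subset M_m(L)$ be the $\mO$-span of the image of $\rho$. It is a $*$-stable order.

\begin{lemma}
After enlarging $L$, there is a lattice $\mO^m=T_1\oplus\dots\oplus T_4$ such that, with $M_{ij}=\Hom(T_j,T_i)$,
\[
M_{ij}^*=M_{5-j,5-i},\qquad E=\bigoplus_{i,j}\varpi^{a_{ij}}M_{ij},\qquad a_{ii}=0,\qquad a_{ij}>0\text{ for }i\ne j,
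\]
and $T_i/\varpi=V_i$.
\end{lemma}

\begin{proof}
The representation $\ol\rho$ is multiplicity free. By \cite[Theorem 1.4.4, Lemma 1.8.2]{BC09}, $E$ has the displayed form for lattices $T_i\subset e_iL^m$, where $e_i^*=e_{5-i}$. Here $a_{ii}=0$, $a_{ij}+a_{jl}\ge a_{il}$, and $a_{ij}+a_{ji}>0$ for $i\neq j$.

Replacing $T_i$ by $\varpi^{x_i}T_i$, with $x\in\Q^4/\Q$, replaces $a_{ij}$ by $a_{ij}-x_i+x_j$. The set of $x$ which make all off-diagonal exponents positive is convex, and it contains $x_i=\frac14\sum_la_{il}$. The map $*$ permutes the corresponding orders $\End(\bigoplus\varpi^{x_i}T_i)$, and so acts on this set by an affine involution. Take a fixed point.
\end{proof}

Partition the pairs $(i,j)$ into nine \emph{types}. The type $0$ consists of the four diagonal pairs. The other eight types are the orbits of $(i,j)\mapsto(5-j,5-i)$ on the off-diagonal pairs. For a type $w$, put
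\[
\mf g_w=\bigoplus_{(i,j)\in w}\Hom(V_j,V_i)\subset M_m(k),\qquad h_w=h^1(\Gal_{F^+,S},\mf g_w).
\]
Put $\kappa=m^2(2\#S+[F^+:\Q])+12$. For the rest of this section we fix a non-empty set $\Omega$ of types such that
\begin{equation}\label{eq:s}
s:=\min_{w\in\Omega}h_w-\sum_{w\notin\Omega}h_w-\kappa>0 .
\end{equation}
We write $(i,j)\in\Omega$ when the type of $(i,j)$ is in $\Omega$. Define
\[
\cL_0=\sum_{(i,j)\in\Omega}E\,M_{ij}\,E,\qquad\mf t=\tr\cL_0\subset\mO,\qquad\cL=\cL_0+\mf tE .
\]
Then $\cL$ is a $*$-stable $E$-bimodule with $\tr\cL=\mf t\neq0$. It has the form $\bigoplus\varpi^{b_{ij}}M_{ij}$, where $b_{ij}\ge0$, with equality for $(i,j)\in\Omega$. Write $\ol E$, $\ol\cL$ and $\ol{\mf t}$ for the tensor products with $k$.

\subsection{First order deformations}

Let $\ol J$ be the radical of $\ol E$. For $i\ne j$, the $(i,j)$ block of $\ol J/\ol J^2$ is either zero or $\Hom(V_j,V_i)$. In the second case the corresponding entry of $\rho$ defines a class $\eta_{ij}\in\HH^1(\Gal_{F,\Sigma},\Hom(V_j,V_i))$, which is non-zero because the image of $\rho$ spans $\ol E$. In the first case put $\eta_{ij}=0$.

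\begin{lemma}\label{lem:Y}
There is a subspace $Y\subset\HH^1(\Gal_{F^+,S},\ol\cL)$ of dimension $s$ such that:
\begin{enumerate}
\item every class in $Y$ is trivial at every $v\in S$;
\item $Y$ injects into $\HH^1(\Gal_{F^+,S},\mf g_w)$ for each $w\in\Omega$;
\item $Y$ injects into $\HH^1(\Gal_{F,\Sigma},\Hom(V_j,V_i))/k\eta_{ij}$ for each off-diagonal $(i,j)\in\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inclusion $\cL\subset M_m(\mO)$ induces an equivariant surjection $\ol\cL\to\bigoplus_{w\in\Omega}\mf g_w$. The radical filtration of its kernel, as a bimodule, has associated graded $\bigoplus_{w\notin\Omega}\mf g_w$. The global Euler characteristic formula gives $h^2(\mf g_w)\le h_w$. So the induced map on $\HH^1$ has cokernel of dimension at most $\sum_{w\notin\Omega}h_w$.

Start with a subspace of $\bigoplus_{w\in\Omega}\HH^1(\mf g_w)$ of dimension $\min_{w\in\Omega}h_w$ which injects into each summand. Intersect it with the image of $\HH^1(\ol\cL)$, and lift the result linearly. By the local Euler characteristic formula, imposing (1) costs at most $m^2(2\#S+[F^+:\Q])$ dimensions. For an off-diagonal $(i,j)\in w$, the map $\HH^1(\Gal_{F^+,S},\mf g_w)\to\HH^1(\Gal_{F,\Sigma},\Hom(V_j,V_i))$ is injective. So imposing (3) costs at most $12$ more.
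\end{proof}

Choose cocycles $z_1,\dots,z_s$ which vanish at $c$ and represent a basis of $Y$. Form the square-zero extensions
\[
B=\mO[[T]]\oplus\mf t^{\oplus s},\qquad\cA=E[[T]]\oplus\cL^{\oplus s},
\]
where $T$ acts on the second summands as $\varpi$. Then $B$ is a complete local ring, with maximal ideal $\mf m_B$. The ring $\cA$ is a finite $B$-algebra with an anti-involution and a trace $\tr:\cA\to B$. We have
\[
\cA/T=E\oplus\ol\cL^{\oplus s},\qquad\cA/(T-\varpi)=E\oplus\cL^{\oplus s}.
\]
Thus $r_0=(1+(z_1,\dots,z_s))\rho$ is a polarised homomorphism $\Gal_{F,\Sigma}\to(\cA/T)^\times$. If we can lift it to $\cA$, then setting $T=\varpi$ gives $s$ tangent vectors in characteristic zero.

\begin{lemma}\label{lem:span}
\begin{enumerate}
\item $A=\cA/\mf m_B\cA$, equipped with $r_0$, is a block algebra.
\item The traces of $r_0$ generate the $k$-algebra $B/(\varpi,T)=k\oplus\ol{\mf t}^{\oplus s}$.
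\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $A=\ol E\oplus(\cL/(\varpi\cL+\mf tE))^{\oplus s}$. The diagonal blocks of $\cL$ lie in $\mf tE$, so the radical $J$ of $A$ has no diagonal blocks. The $(i,j)$ block of $J/J^2$ is that of $\ol J/\ol J^2$, together with $s$ copies of $\Hom(V_j,V_i)$ if $(i,j)\in\Omega$.

By (H1), the span of $r_0(H)$ surjects onto $A/J$. If it is not all of $A$, it does not surject onto $A/J^2$. Then $A/J^2$ has a quotient whose radical is a single copy of some $\Hom(V_j,V_i)$, and in which the span meets the radical trivially. The corresponding extension of $V_j$ by $V_i$ splits over $H$. It splits over $\Gal_{F,\Sigma}$ too, because $\Hom_H(V_j,V_i)=0$. But its class is a non-trivial linear combination of the classes attached to the copies just listed. These are $\eta_{ij}$, if it is non-zero, and the $(i,j)$ components of the $z_l$, if $(i,j)\in\Omega$. They are independent by Lemma \ref{lem:Y}(3), a contradiction.

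(2) If not, some non-zero combination $z$ of the $z_l$ has the property that $(1+z)\rho$, with values in $\ol E\oplus\ol\cL$, has all its traces in $k$. Let $A'$ be the span of its image.

Suppose that $0\in\Omega$. Then $\mf t=\mO$, and the diagonal blocks define first order deformations of the $V_i$. The image of $A'$ in the product of the diagonal blocks contains the four central idempotents. So each of these deformations has constant trace, and is therefore trivial. This contradicts Lemma \ref{lem:Y}(2).

Suppose that $0\notin\Omega$. By the definition of $\mf t$, there are $x\in\ol\cL$ and $y\in\ol J$ with $\tr(xy)\neq0$ in $\ol{\mf t}$. By (1), $A'$ contains elements $x'$ and $y'$ congruent to $x$ and $y$ modulo the image of $\mf tE$ in $\ol\cL$. The trace $\ol E\to k$ vanishes on $\ol J$, so $\tr(x'y')=\tr(xy)\notin k$. This is again a contradiction.
\end{proof}

\subsection{Lifting}

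Let $Q_N$ be the sets given by Corollary \ref{cor:primes} for the block algebra $A$.

\begin{proposition}\label{prop:liftN}
For every $N$, the reduction of $r_0$ modulo $\mf m_B^N$ lifts to a polarised homomorphism $r_N:\Gal_{F,S\cup Q_N}\to(\cA/\mf m_B^N\cA)^\times$ such that:
\begin{enumerate}
\item for $v\in S$, the restriction $r_N|_{G_v}$ is conjugate to $\rho|_{G_v}$;
\item for $v\in Q_N$, equation \eqref{eq:TW} holds with $\delta_v\in1+TB$.
\end{enumerate}
\end{proposition}

\begin{proof}
The homomorphism $r_0$ satisfies (1) by Lemma \ref{lem:Y}(1), and satisfies (2) with $\delta_v=1$. We lift along a chain of ideals of $B$ from $(T)+\mf m_B^N$ down to $\mf m_B^N$. At one step we have $I'\subset I$ with $I/I'=kb$, and multiplication by $b$ presents $M=I\cA/I'\cA$ as a quotient of $A$ by a $*$-stable ideal.

Local lifts of the required form exist. At $v\in S$ we lift the conjugating element. At $v\in Q_N$ we lift $\delta_v$ and the image of $\varphi_v$, and define the image of $\sigma_v$ by \eqref{eq:TW}. The tame relation holds, because the two images commute and $\delta_v^{p^N}=1$ modulo $\mf m_B^N$. Twisting this local lift by a cocycle whose value on $\sigma_v$ lies in $ke_v$ preserves (2): it changes $\delta_v$ by a multiple of $b$, and it changes $e_v$ by an element of $M$, which $\delta_v-1$ kills.

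By Corollary \ref{cor:primes} and Poitou--Tate duality, $\HH^2(\Gal_{F^+,S\cup Q_N},M)$ injects into the sum of the local groups. So a global lift exists. For the same reason $\HH^1(\Gal_{F^+,S\cup Q_N},M)$ surjects onto the sum of the local groups modulo the conditions defining $\HH^1_{Q_N}(M)$. So the global lift can be twisted to satisfy (1) and (2).
\end{proof}

\section{Counting congruences}\label{sec:count}

In this section we compare the deformation just constructed with a patched space of automorphic forms.

\subsection{The definite unitary group}

Since $[F^+:\Q]$ is even, there is a unitary group $G/F^+$ in $m$ variables, split by $F$, which is compact at infinity and quasi-split at all finite places. By \cite[Th\'eor\`eme 5.4]{Lab}, $\Pi$ descends to an automorphic representation of $G$ which is trivial at infinity, unramified at inert places, and equal to $\Pi$ at split places.

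Let $U=\prod U_v$ be a compact open subgroup with $U_v$ hyperspecial for $v\notin S$ and $U_v=I_v$ for $v\mid p$. Assume that $G(F^+)$ meets every conjugate of $U$ trivially. Let $\theta$ be a product of affine generic characters of the $I_v$, and put
\[
\mathcal S(U)=\{\phi:G(F^+)\backslash G(\A_{F^+}^\infty)\to\mO\ :\ \phi(gu)=\theta(u)\phi(g)\text{ for }u\in U\}.
\]
We suppose that $U$ and $\theta$ are chosen so that the descent of $\Pi$ contributes to $\mathcal S(U)$. By \cite[Corollaire 5.3]{Lab}, every eigenform in such a space has a base change. It is supercuspidal at $p$, hence cuspidal. So the eigenform is generic at all split places, and the facts recalled in \S2.1 apply to it.

Let $D$ be the $\mO$-rank of the localisation $\mathcal S(U)_{\ol\rho}$ at the maximal ideal of $\ol\rho$.

\begin{theorem}\label{thm:count}
For every non-empty set $\Omega$ of types,
\[
\min_{w\in\Omega}h_w\le\sum_{w\notin\Omega}h_w+\kappa+\log_2D .
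\]
Consequently $\sum_wh_w\le511\,(\kappa+\log_2D)$.
\end{theorem}

To get the second statement from the first, list the nine numbers $h_w$ in increasing order and take for $\Omega$ the final segments of the list. By induction the $j$th number is at most $2^{j-1}(\kappa+\log_2D)$. For the first statement we may assume \eqref{eq:s} and use the notation of Section \ref{sec:order}. We must show that $2^s\le D$.

For a Taylor--Wiles set $Q$, let $\Delta_Q$ be the maximal $p$-quotient of $\prod_{v\in Q}k(v)^\times$. Let $[\sigma_v]\in\Delta_Q$ correspond to $\sigma_v$ under class field theory. The next lemma is a form of \cite[\S5]{Tho}.

\begin{lemma}\label{lem:MQ}
There are a subgroup $U_1(Q)\subset U$ and a Hecke-stable direct summand $M_Q$ of $\mathcal S(U_1(Q))_{\ol\rho}$ which is free of rank $D$ over $\mO[\Delta_Q]$. The Galois representation of any eigenform in $M_Q\otimes\ol\Q_p$ satisfies \eqref{eq:TW} at each $v\in Q$, with $\delta_v$ the eigenvalue of $[\sigma_v]$. The eigenvalues of $\Pi$ occur in $M_Q$, with trivial action of $\Delta_Q$.
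\end{lemma}

\begin{proof}
Let $m_v$ be the multiplicity of $\alpha_v$. Let $U_{0,v}$ be the parahoric subgroup of type $(m-m_v,m_v)$, and let $U_{1,v}$ be the kernel of the map $U_{0,v}\to\Delta_{\{v\}}$ given by the determinant of the last block. These define $U_0(Q)$ and $U_1(Q)$. The module $\mathcal S(U_1(Q))$ is free over $\mO[\Delta_Q]$, with invariants $\mathcal S(U_0(Q))$.

The double cosets of $\operatorname{diag}(1_{m-m_v},\varpi_v1_j,1_{m_v-j})$ commute with each other and with $\Delta_Q$. On the Jacquet module they act as the Hecke operators of the last block, up to powers of the norm of $v$. Let $M_Q$ be the summand on which the associated Hecke polynomial reduces to $(X-\alpha_v)^{m_v}$ for each $v\in Q$.

Let $\pi_v$ be the component at $v$ of an eigenform in $\mathcal S(U_1(Q))_{\ol\rho}$. Its cuspidal support consists of tame characters. It is generic and $v$ has norm $1$ mod $p$, so $\pi_v$ is induced from $\pi'\otimes\pi''$, where $\pi''$ collects the characters congruent to $\alpha_v$. By the geometric lemma, our summand of $\pi_v^{U_{1,v}}$ is the space of invariants of $\pi'\otimes\pi''$ under the Levi part of $U_{1,v}$. This space is non-zero exactly when $\pi'$ is unramified and $\pi''$ is an unramified representation twisted by a character of $\Delta_{\{v\}}$. It is then a line.

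Local-global compatibility now gives \eqref{eq:TW}. We also see that $M_Q^{\Delta_Q}[1/p]\simeq\mathcal S(U)_{\ol\rho}[1/p]$ as Hecke modules, which gives the remaining claims.
\end{proof}

\subsection{Patching}

Let $G_N^+$ be the Galois group over $F^+$ of the maximal pro-$p$ extension of $F(\ol\rho,\zeta_p)$ unramified outside $S\cup Q_N$. Let $G_N\supset P_N$ be the subgroups fixing $F$ and $F(\ol\rho,\zeta_p)$. Since $\#Q_N=q$, the number of generators of $P_N$ is bounded. So for each $j$, the quotient of $G_N^+$ by the $j$th term of the Frattini series of $P_N$ has bounded order.

Fix a non-principal ultrafilter on the set of integers $N$; the words ``almost all'' and ``limit'' refer to it. For each $j$, take the ultraproduct of the quotients above. Let $\Gamma^+=\Gamma\rtimes\langle c\rangle$ be the inverse limit of these finite groups. It is topologically finitely generated. It comes with homomorphisms $G_v\to\Gamma$ for $v\in S$, and with limits $(\varphi_i,\sigma_i,\alpha_i)$, $1\le i\le q$, of the Taylor--Wiles data. Any finite quotient of $\Gamma^+$, together with this structure, is a quotient of $G_N^+$ for almost all $N$. We regard $\rho$ and $\eps$ as representations of $\Gamma$.

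The $r_N$ of Proposition \ref{prop:liftN} have a limit
\[
r_\infty:\Gamma\to\cA^\times .
\]
It is polarised and lifts $r_0$. It is conjugate to $\rho$ on each $G_v$, and it satisfies \eqref{eq:TW} at each $i$ with $\delta_i\in1+TB$.

Put $S_\infty=\mO[[y_1,\dots,y_q]]$, and map it onto $\mO[\Delta_{Q_N}]$ by sending the $1+y_i$ to the $[\sigma_v]$. Choose a basis of $M_{Q_N}$. Let $\T_N\subset M_D(\mO[\Delta_{Q_N}])$ be generated by the unramified Hecke operators at split places and by $\Delta_{Q_N}$. It is reduced and $\mO$-flat, and it carries a pseudocharacter $t_N:G_N\to\T_N$. The $t_N$ have a limit $t:\Gamma\to M_D(S_\infty)$. For this we need $t_N$, taken modulo a fixed open ideal of $S_\infty$, to factor through a fixed step of the Frattini series. This holds because the faithful quotient of the group algebra is a generalised matrix algebra \cite[Theorem 1.4.4]{BC09} over a ring of bounded order, so that its radical has bounded index of nilpotence.

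Let $\T_\infty$ be the $S_\infty$-algebra generated by the values of $t$. It is commutative, and it acts faithfully on $M_\infty=S_\infty^D$. In particular it is finite and torsion-free over $S_\infty$. By the last assertion of Lemma \ref{lem:MQ}, there is a homomorphism $x_0:\T_\infty\to\mO$ with $x_0\circ t=\tr\rho$ and $x_0(y_i)=0$.

\begin{proposition}\label{prop:smooth}
Let $x:\T_\infty\to\mO$ be an $\mO$-algebra homomorphism. Suppose that $x\circ t=\tr\rho_x$, where $\rho_x:\Gamma\to E^\times$ is polarised, congruent to $\rho$ modulo $\varpi E$, and conjugate to $\rho$ on $G_v$ for each $v\in S$. Let $\mathcal D_x$ be the functor on artinian local $L$-algebras of polarised deformations of $\rho_x$ which are de Rham on $G_v$ for $v\mid p$ and satisfy \eqref{eq:TW} at each $i$. Then the completion $\wh\T_x$ of $\T_\infty[1/p]$ at $x$ pro-represents $\mathcal D_x$, and is regular of dimension $q$.
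\end{proposition}

\begin{proof}
By Nakayama's lemma the image of $\rho_x$ spans $E$, so $\rho_x$ is absolutely irreducible. Hence $t$ is the trace of a deformation of $\rho_x$ to $\wh\T_x$. We first check that this deformation satisfies the conditions defining $\mathcal D_x$. The identities
\[
t(cgc)=\eps(g)^{1-m}t(g^{-1}),\qquad t\bigl(g\,(\sigma_i-1-y_ie_{\alpha_i}(\varphi_i))\bigr)=0
\]
hold for the $t_N$, and so hold in the limit. They give the polarisation and \eqref{eq:TW}.

For the de Rham condition, let $C$ be the image of $\T_\infty$ in an artinian quotient of $\wh\T_x$. Let $\Lambda$ be the $C$-module of functions $\Gamma\to C$ spanned by the right translates of $t$. It is a lattice in a sum of copies of our deformation. Let $\Lambda_j$ be its image in the functions with values in $C/p^j$. For almost all $N$, the pseudocharacter $t\bmod p^j$ is a specialisation of $t_N$. So $\Lambda_j$ is, as a $G_v$-module, a quotient of the analogous lattice for $t_N$, which lies in a sum of automorphic Galois representations.

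These representations have Hodge--Tate weights $0,\dots,m-1$. They become semistable over one fixed extension of $F_v$, since only finitely many inertial types occur. Each $\Lambda/p^a$ is a quotient of some $\Lambda_j$. Liu's theorem \cite{Liu} says that a lattice is semistable if all its reductions modulo $p^a$ are subquotients of lattices in semistable representations with weights in a fixed interval. So $\Lambda[1/p]$ is potentially semistable.

Now $\mathcal D_x$ is pro-represented by a ring $R_x$, and we have a map $R_x\to\wh\T_x$. It is surjective, because its image contains the $y_i$ and the values of $t$. The target has dimension $q$, since $\T_\infty$ is finite and torsion-free over $S_\infty$. It remains to show that the tangent space of $\mathcal D_x$ has dimension at most $q$.

Put $\nu=[F^+:\Q]\,m(m-1)/2$ and $h^0_v=h^0(G_v,\ad\rho)$. For $v\in S$ not dividing $p$, genericity of $\Pi_v$ gives $\HH^2(G_v,\ad\rho)=0$ \cite[Lemma 1.3.2]{BLGGT}, so $h^1(G_v,\ad\rho)=h^0_v$. For $v\mid p$ the Weil--Deligne representation is irreducible, so by \cite[\S3]{BK}
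\[
\dim\HH^1_g(G_v,\ad\rho)=h^0_v+[F^+_v:\Q_p]\,m(m-1)/2 .
\]
Hence the tangent space has dimension at most $\dim K+\sum_{v\in S}h^0_v+\nu$, where $K$ is the subspace of classes which are trivial on every $G_v$.

Let $\mathcal Z$ be the $L$-vector space of tuples $(z,(x_v)_{v\in S})$ of the following kind. The entry $z$ is a cocycle of $\Gamma^+$ in $M_m(L)$ such that the corresponding first order deformation of $\rho_x$ satisfies \eqref{eq:TW} at each $i$. The entry $x_v\in M_m(L)$ has coboundary $z|_{G_v}$. As $\Gamma^+$ has no invariants in $M_m(L)$,
\[
\dim\mathcal Z=\dim K+m^2+\sum_{v\in S}h^0_v .
\]
The tuples with values in $E$ form a lattice in $\mathcal Z$. Its reduction injects into the analogous space $\ol{\mathcal Z}$ for the module $\ol E$. For almost all $N$ we may compute $\ol{\mathcal Z}$ on $G_N^+$, and we find
\[
\dim\ol{\mathcal Z}=\dim\HH^1_{Q_N}(\ol E)+m^2-h^0(\Gal_{F^+},\ol E)+\sum_{v\in S}h^0(G_v,\ol E).
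\]

We evaluate this by the Greenberg--Wiles formula. The dual terms vanish by Corollary \ref{cor:primes}, as $\ol E$ is a quotient of $A$. Each $v\in S$ contributes $-h^0(G_v,\ol E)$, and each $v\in Q_N$ contributes $1$. Each real place contributes $-m(m-1)/2$, because the pairings \eqref{eq:pairing} are symmetric. Thus $\dim\ol{\mathcal Z}=m^2+q-\nu$. It follows that $\dim K+\sum_{v\in S}h^0_v+\nu\le q$.
\end{proof}

\subsection{The multiplicity estimate}

\begin{proof}[Proof of Theorem \ref{thm:count}]
The projection of $r_\infty$ to $E[[T]]$ deforms $\rho$, and its reductions over the rings $L[T]/(T^j)$ are points of $\mathcal D_{x_0}$. Proposition \ref{prop:smooth} gives a homomorphism $\T_\infty\to L[[T]]$ which sends $t$ to the trace of this projection and $1+y_i$ to the image of $\delta_i$. It therefore has values in $\mO[[T]]$. Setting $T=\varpi$ gives a point $x_1:\T_\infty\to\mO$, which again satisfies the hypotheses of Proposition \ref{prop:smooth}.

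Put $B_1=B/(T-\varpi)=\mO\oplus\mf t^{\oplus s}$. The reduction of $r_\infty$ modulo $T-\varpi$ is a point of $\mathcal D_{x_1}(B_1[1/p])$. By the proposition we get a homomorphism
\[
\beta:\T_\infty\to B_1,\qquad\beta\circ t=\tr r_\infty,\qquad\beta(y_i)=\delta_i-1\in\varpi B_1 .
\]
It is surjective by Lemma \ref{lem:span}(2). So we can choose $t_i\in\T_\infty$ such that the elements $y_i'=y_i-\varpi t_i$ lie in $\ker\beta$.

The module $M'=M_\infty/(y_1',\dots,y_q')$ satisfies $M'/\varpi=M_\infty/(\varpi,y_1,\dots,y_q)=k^D$. It is therefore generated by $D$ elements over $\mO$. Let $\wh M$ be the completion of $M_\infty[1/p]$ at $x_1$. This is a faithful module over the regular local ring $R=\wh\T_{x_1}$ of dimension $q$, and $\wh M/(y'_1,\dots,y'_q)$ has length at most $D$. In particular the $y_i'$ form a system of parameters of $R$.

The ring $R/(y'_1,\dots,y'_q)$ surjects onto $B_1[1/p]$, which has embedding dimension $s$. After an $L$-linear change of the $y_i'$, we may therefore assume that $s$ of them lie in $\mf m_R^2$. By \cite[Theorem 14.9]{Mat},
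\[
D\ge\operatorname{length}\bigl(\wh M/(y'_1,\dots,y'_q)\bigr)\ge2^s\,e(\mf m_R,\wh M)\ge2^s.\qedhere
\]
\end{proof}

\section{Rank bounds}\label{sec:final}

It remains to choose the auxiliary data economically and to bound $D$. Implied constants depend only on $n$ and $[F:\Q]$. Put $P=\prod_{\ell\in\Sigma}\ell$. We use two standard facts. A number field of bounded degree which is unramified outside $\Sigma$ has discriminant $P^{O(1)}$. By Linnik's theorem, the least prime in an invertible residue class modulo $a$ is $a^{O(1)}$.

\subsection{The general linear group}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may add $2$ and $3$ to $\Sigma$. Write $\mathsf N=\mathsf N(V,\Sigma)$.

\emph{The twist.} Let $t$ be the least prime other than $p$ which exceeds $2[F:\Q](n+1)^2+1$. Let $\ell_1$ be the least prime which is $1$ mod $tP$. Let $\psi$ be a Dirichlet character of order $t$ and conductor $\ell_1$, with values in $\ol\F_p^\times$. Put $\Sigma'=\Sigma\cup\{\ell_1\}$, $V_1=V\otimes\psi$ and $V_2=\psi$, and define $\ol\rho$ by \eqref{eq:rhobar}.

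We check that $\ol\rho$ is decomposed generic. Let $F_1$ be the Galois closure over $\Q$ of $F(V,\zeta_p)$. Consider the primes $\ell$ whose Frobenius in $F_1$ is that of a prime as in (c). For these, the ratios of eigenvalues within $W$ and within $W^{c,\vee}$ are as required. The field of $\psi$ is totally ramified at $\ell_1$, so it is disjoint from $F_1$, and we may prescribe $\psi(\ell)^2$ freely among $t$ values. The ratios between the two halves of $\ol\rho$ exclude at most $2[F:\Q](n+1)^2$ of these values. So a suitable $\ell$ exists. Proposition \ref{prop:lift} now gives a $\Sigma'$-form $\Pi$ on $\GL_m/F$ with reduction $\ol\rho$, where $m=2n+2$.

\emph{Base change.} Let $\ell_2$ be the least prime which is $-1$ mod $8P\ell_1$, and put $F'=F(\sqrt{-\ell_2})$. Every prime of $\Sigma'$ splits in $\Q(\sqrt{-\ell_2})$, so the places above $\Sigma'$ split in both $F'/F$ and $F'/F'^+$. The other finite places are unramified in $F'/F'^+$, because $F$ contains an imaginary quadratic field unramified outside $\Sigma$. Also $[F'^+:\Q]=[F:\Q]$ is even. The base change $\Pi'$ of $\Pi$ to $F'$ \cite{AC} is a $\Sigma'$-form.

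The extension $F'/F$ is ramified at $\ell_2$, so passing to $F'$ does not change the image of $(\ol\rho,\eps)$. In particular $\zeta_p\notin F'$. The extension $F(\zeta_{p^\infty})/F(\zeta_p)$ is procyclic and pro-$p$, and $p>n$. By Clifford theory, (b) remains true over $F'(\zeta_{p^\infty})$. A generator of tame inertia above $\ell_1$ gives (H2), and (H1) follows. So $F'$, $\Sigma'$ and $\Pi'$ satisfy the assumptions of \S\ref{ssec:setup}.

\emph{The level.} Let $v\nmid p$ be a place of $F'$ above $\Sigma'$. Swan conductors are unchanged by reduction mod $p$. So the conductor exponent of $\Pi'_v$ is at most
\[
a_v=m+\operatorname{ord}_v\bigl(4\,\mf f(V)\,\mf f(V)^c\bigr).
\]
At the place of $F'^+$ below $v$, take the principal congruence subgroup of level $\varpi_v^{a_v}$. At the places above $p$ take the pro-$p$ Iwahori subgroup, and let $\theta$ be a character contained in $\Pi'$. The resulting group $U$ is torsion-free above $2$, and the descent of $\Pi'$ contributes to $\mathcal S(U)$. If $U_0\supset U$ is hyperspecial at every place, then $\log[U_0:U]\ll\log\mathsf N$.

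Let $\eta$ be the quadratic character of $F'/F'^+$. The mass formula \cite{GHY} gives
\[
D\le\#\bigl(G(F'^+)\backslash G(\A^\infty_{F'^+})/U\bigr)=[U_0:U]\cdot2^{1-m[F'^+:\Q]}\prod_{j=1}^m|L(1-j,\eta^j)| .
\]
We use the class number formula for $j=1$ and the functional equation for $j\ge2$. They bound the product by a constant times a bounded power of $|D_{F'}|$. Hence $\log D\ll\log\mathsf N$. Clearly $\kappa\ll\log\mathsf N$ as well. Theorem \ref{thm:count} gives $\sum_wh_w\ll\log\mathsf N$.

For the type $w=\{(1,2),(3,4)\}$, the module $\mf g_w$ is induced from $V|_{\Gal_{F'}}$. The module $\mf g_0$ is induced from $(\ad V\oplus1)|_{\Gal_{F'}}$. Since $p$ is odd, $\HH^1(\Gal_{F,\Sigma},-)$ injects into $\HH^1(\Gal_{F',\Sigma'},-)$. Shapiro's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:selmer}]
Let $V$ be the reduction of $r_\pi$. Let $\Sigma$ be any finite set containing $p$ and the primes at which $F$ or $\pi$ ramifies. We show that
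\begin{equation}\label{eq:anyF}
h^1(\Gal_{F,\Sigma},V)\ll\log\mathsf N(V,\Sigma).
\end{equation}
This suffices, because $\dim\HH^1_f(F,r_\pi)\le h^1(\Gal_{F,\Sigma},r_\pi)\le h^1(\Gal_{F,\Sigma},V)$ and $\mf f(V)$ divides $\mf n$.

Let $\ell_0$ be the least prime which is $-1$ mod $8P$. Then $p$ splits in $\Q(\sqrt{-\ell_0})$. This field is disjoint from the Galois closure of $F(V,\zeta_p)$, so (a)--(c) still hold over $F(\sqrt{-\ell_0})$. The base change of $\pi$ is cuspidal, as $\pi$ is unramified above $\ell_0$. Its eigenvalues occur in the cohomology of an algebraic local system \cite[Theorem 2.4.10]{ACC}, and a lattice in this local system becomes trivial mod $\varpi$ when the level at $p$ is small. So the restriction of $V$ is automorphic of level $\Sigma\cup\{\ell_0\}$, and Theorem \ref{thm:main} gives \eqref{eq:anyF}.
\end{proof}

\subsection{Modular forms and abelian varieties}

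\begin{lemma}\label{lem:gl2}
Let $p$ be odd and let $\Delta\subset\GL_2(\ol\F_p)$ be a finite irreducible subgroup. Then some element of $\Delta$ has two distinct eigenvalues, both different from $1$.
\end{lemma}

\begin{proof}
If an element of the derived group $\Delta'$ has an eigenvalue other than $\pm1$, that element will do. Otherwise $\Delta'$ is a $p$-group up to signs. Its Sylow $p$-subgroup is normal in $\Delta$, hence trivial, so $\Delta'=\{\pm1\}$. All squares in $\Delta$ are then scalar. Choose $x,y\in\Delta$ with $xy=-yx$. The elements $x$, $y$ and $xy$ have trace zero, and $(xy)^2=-x^2y^2$. So one of them has eigenvalues $\pm\lambda$ with $\lambda^2\ne1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gl2}]
We may assume that $V$ is semisimple. Suppose first that $V|_{\Gal_{\Q(\zeta_p)}}$ is irreducible. By Khare--Wintenberger \cite{KW}, $V$ comes from a newform of weight at least $2$ and level $\mf f(V)$. Lemma \ref{lem:gl2} and Chebotarev's theorem give a prime $\ell\equiv1\bmod p$ as in (c). So \eqref{eq:anyF} applies, with an absolute constant.

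Otherwise $V$ is a sum of two characters, or is induced from a character of the quadratic subfield of $\Q(\zeta_p)$. By Shapiro's lemma it suffices to bound $h^1(\Gal_{K,\Sigma},\chi)$, where $K$ is $\Q$ or that subfield and $\chi$ is a character with $N_{K/\Q}\mf f(\chi)\le\mf f(V)$.

Suppose that $\chi^2$ is non-trivial on $\Gal_{\Q(\zeta_p)}$. A group is not the union of two proper subgroups, so some element of $\Gal_{\Q(\zeta_p)}$ lies neither in the kernel of $\chi$ nor in that of its conjugate over $\Q$. Hence (a)--(c) hold with $n=1$, and \eqref{eq:anyF} applies to the Teichm\"uller lift of $\chi$.

In the remaining case $K'=K(\chi,\zeta_p)$ has degree dividing $2(p-1)$. Then
\[
h^1(\Gal_{K,\Sigma},\chi)\le h^1(\Gal_{K',\Sigma},\F_p)\le\log_ph_{K'}+[K':\Q](\#\Sigma+1)
\]
by Kummer theory, where $h_{K'}$ is the class number. By Minkowski's bound the right side is $O_p(\log P)$.
\end{proof}

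\begin{proof}[Proof of Theorem \ref{thm:rank}]
(1) Both sides are additive in $A$ and invariant under isogeny. By \cite{Rib04} and \cite{KW} we may therefore assume that $A$ is attached to a newform of weight $2$, level $N\ge11$ and Hecke field $K$. Then $[K:\Q]=\dim A$ and $N_A=N^{\dim A}$.

Let $\lambda\mid7$ be a prime of $K$, let $\Sigma$ be the set of primes dividing $7N$, and let $V$ be a reduction of the $\lambda$-adic Tate module $V_\lambda A$. By Kummer theory and Theorem \ref{thm:gl2},
\[
\dim_K(A(\Q)\otimes\Q)\le\dim_{K_\lambda}\HH^1(\Gal_{\Q,\Sigma},V_\lambda A)\le h^1(\Gal_{\Q,\Sigma},V)\le C_7\log(7N^2).
\]
Multiplying by $[K:\Q]$ gives $\rank A(\Q)\le3C_7\log N_A$.

(2) In the same way, the multiplicity is at most $h^1(\Gal_{\Q,\Sigma},E[7]\otimes\ol\chi^{-1})$, where $\Sigma$ is the set of primes dividing $7N_Ef_\chi$. This representation is odd, and its conductor is at most $N_Ef_\chi^2$. Apply Theorem \ref{thm:gl2}.
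\end{proof}

\begin{remark}
Under the generalised Riemann hypothesis, Mestre's analytic bound for a newform of weight $2$ and level $N$ improves to $O(\log N/\log\log N)$. Our argument does not give this saving. Nor does it treat abelian varieties which are not of $\GL_2$-type, since Proposition \ref{prop:lift} needs the residual representation to be automorphic.
\end{remark}

\end{document}
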